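\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\backslash}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\mBR}{m^{\operatorname{BR}}}

\begin{document}
\title[Measure rigidity and Fuchsian ends]{Measure rigidity of unipotent actions and arithmetic manifolds with Fuchsian ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

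\begin{abstract}
Let $\M$ be an arithmetic convex cocompact hyperbolic $n$-manifold of infinite volume with Fuchsian ends. We classify the ergodic Radon measures on its frame bundle for every connected unipotent subgroup of dimension at least two: each is carried by a closed orbit, or is a translate of a Burger-Roblin measure of a totally geodesic submanifold. One-parameter subgroups are included when the boundary of the convex core has a collar of width one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the invariant measures of unipotent actions on the frame bundle of a hyperbolic manifold of infinite volume. For arithmetic manifolds with Fuchsian ends, we prove the analogue of Ratner's measure classification theorem \cite{Ra} for Radon measures. The unipotent group may have any codimension in the horospherical group. It follows that large balls in a generic geodesic plane equidistribute with respect to the base eigenfunction of the Laplacian.

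\medskip

Let $G=\SO^\circ(n,1)$, $n\ge3$, and let $\G<G$ be a torsion-free convex cocompact subgroup of infinite covolume. Denote by $\Lambda$ its limit set, by $\delta$ its critical exponent and by $D\subset\bH^n$ the convex hull of $\Lambda$. The manifold $\M=\G\ba\bH^n$ has {\it Fuchsian ends} if its convex core $\G\ba D$ has non-empty interior and totally geodesic boundary. We call $\M$ {\it arithmetic} if a finite index subgroup of $\G$ is conjugate into the group of integral isometries of a quadratic form over a totally real field, of signature $(n,1)$ at one real place and definite at the others. Examples exist in every dimension: cut one of Millson's closed manifolds \cite{Ml} along an embedded geodesic hypersurface.

The frame bundle of $\M$ is $X=\G\ba G$. Let $A=\{a_s\}$ be the frame flow, $N\simeq\R^{n-1}$ its expanding horospherical group, and $x^\pm$ the endpoints of the geodesic of a frame $x$. The Burger-Roblin (BR) measure $\mBR$ is an infinite $N$-invariant Radon measure supported on
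$$\Omega_+=\{x\in X:x^-\in\Lambda\}.$$
Every non-trivial connected unipotent subgroup of $G$ is conjugate to
$$U=\{u_t:t\in\R^k\}=N\cap\SO^\circ(k+1,1),\qquad 1\le k\le n-1.$$
Let $d_0>0$ be the least distance between two boundary hyperplanes of $D$. We will assume that
\begin{equation}\label{star} k\ge2\qquad\text{or}\qquad d_0\ge2.\end{equation}

A {\it plane} is a complete totally geodesic subspace of $\bH^n$. We call a plane $S$ of dimension $d>k$ {\it closed} if its $\G$-orbit is locally finite and $\partial S$ meets $\Lambda$, and {\it proper} if $d<n$. For an oriented closed plane $S$ with stabilizer $\G_S$, let $X_S\subset X$ be the image of the frames whose first $d$ vectors form a positive frame of $S$. It is a principal $\SO(n-d)$-bundle over the frame bundle of $\G_S\ba S$. A {\it BR measure of $S$} is a measure on $X_S$ which is invariant under $N\cap\SO^\circ(d,1)$ and projects to a positive multiple of the BR measure of $\G_S\ba S$. When $\G_S\ba S$ is compact, the latter is the Haar measure.

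Our main result is:
\begin{thm}\label{main}
Let $\M$ be arithmetic with Fuchsian ends, and assume \eqref{star}. Let $\mu$ be a $U$-invariant ergodic Radon measure on $X$. Then one of the following holds:
\begin{enumerate}
\item $\mu$ is carried by a closed $U$-orbit in $X-\Omega_+$;
\item a translate of $\mu$ by an element of the centralizer of $U$ is a BR measure of a closed plane $S$, possibly $S=\bH^n$.
\end{enumerate}
The $U$-ergodic BR measure of a given $S$ is unique up to scalars and translation by $\SO(n-d)$.
\end{thm}

The first $k+1$ vectors of $x$ span a plane $P(x)$. We call $x\in\Omega_+$ {\it singular} if some proper closed plane $S$ is {\it tangent} to $x$, meaning that $x^-\in\partial S$ and $T_{x^-}\partial P(x)\subset T_{x^-}\partial S$. A {\it generic measure} is a non-zero $U$-invariant Radon measure on $\Omega_+$ for which the singular set is null. Theorem \ref{main} reduces to:

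\begin{thm}\label{unique}
Under the same hypotheses, every generic measure is a multiple of $\mBR$.
\end{thm}

The measure $\mBR$ projects to $\phi_0\,d\mathrm{vol}$ on $\M$, where $\phi_0$ is the positive base eigenfunction of the Laplacian. We deduce:

\begin{cor}\label{equi}
Under the same hypotheses, let $P$ be a plane of dimension $k+1<n$ contained in no proper closed plane, and let $p\in P\cap D$. For $f_1,f_2\in C_c(\M)$ with $\int f_2\phi_0\ne0$,
$$\lim_{s\to\infty}\frac{\int_{P\cap B(p,s)}f_1}{\int_{P\cap B(p,s)}f_2}=\frac{\int_\M f_1\phi_0}{\int_\M f_2\phi_0}.$$
\end{cor}

For $U=N$, Theorem \ref{main} is due to Burger, Roblin and Winter \cite{Bu,Ro,Wi}. The study of smaller $U$ began with Mohammadi and Oh \cite{MO1}, who showed that $\mBR$ is $U$-ergodic if $\delta>n-1-k$; Maucourant and Schapira \cite{MS} extended this. For manifolds with Fuchsian ends, $U$-orbit closures were classified by McMullen, Mohammadi and Oh \cite{MMO} for $n=3$ and by Lee and Oh \cite{LO} in general. Oh asked, for $n=3$, whether the corresponding measure classification holds \cite[\S7]{Oh1}. Recently Miller \cite{Mi} classified the Radon measures invariant under the semisimple group $\SO^\circ(k+1,1)$, and we use his theorem.

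\begin{remark}\label{rem}
(1) We do not treat non-arithmetic manifolds, nor the case $k=1$, $d_0<2$. Oh's question is therefore not settled in full.

(2) Our growth estimates also show that in any manifold with Fuchsian ends, the critical exponents of pairwise inequivalent maximal proper closed planes of dimension $d\ge3$ tend to $\delta-(n-d)$. Oh \cite{Oh2} proved this for $d\ge4$, and for $d=3$ under a condition on $\delta$ involving bounds toward the Ramanujan conjecture.
\end{remark}

\medskip

We now describe the proof of Theorem \ref{unique}, starting from the finite measure case. Two nearby typical orbits drift apart at some time scale $e^s$. The drift yields new invariance if a definite proportion of the returns to a compact set up to time $e^s$ occur where the drift is visible. For a finite measure every large scale has this property. For $\mBR$, the window theorem of \cite{MO1} supplies such scales, and the regularity of the Patterson-Sullivan measure supplies pairs of points diverging at any prescribed scale. For an unknown infinite measure neither is available. The scales at which orbits return and those at which they separate might alternate forever.

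We exclude this by counting. Put
$$\beta=\delta-(n-1-k).$$
Away from finitely many closed planes, we show that $P\cap D$ grows at exponential rate at most $\beta+\e$ for every $(k+1)$-plane $P$. We also show that the returns of a typical point grow at rate at least $\beta-\e$. Since the rates match, almost all scales are good windows. Without new invariance, orbits can then separate only at the few remaining scales, so there are few distinct orbit pieces. By the pigeonhole principle, a typical plane is almost preserved by many elements of $\G$. A closing lemma, the only place where arithmeticity is used, puts it closer to a closed plane than a generic measure allows.

The upper bound on growth comes from this same argument. Planes of extremal growth produce a generic measure for which the matching lower bound is automatic. That measure must be $\mBR$, which determines the extremal rate. For the lower bound we run a random walk along $P\cap D$. An entropy inequality shows that its stationary measures are reversible, Miller's theorem identifies them, and the entropy of the walk bounds the growth from below.

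Several tools are borrowed. Polynomial divergence is used as in \cite{Ra,Li,MO1}, and thickness of return times as in \cite{MMO}. The estimates near closed planes adapt \cite{DM,EMM,MO2}, and the closing lemma follows the pattern of \cite{EMV,LM}. The entropy inequality is in the spirit of \cite{LY,MT}. Bounding growth by the entropy of a stationary walk is the method of \cite{AHL}.

\section{Planes and the BR measure}
\subsection{Notation}
Write $\R^{n+1}=\R e^+\oplus\R^{n-1}\oplus\R e^-$ with the form $Q(ce^++t+c'e^-)=|t|^2-2cc'$, and let $o=(e^++e^-)/\sqrt2\in\bH^n$. Then $a_se^\pm=e^{\pm s}e^\pm$, and $n_t\in N$ fixes $e^-$ and sends $e^+$ to $e^++\sqrt2\,t+|t|^2e^-$. Thus $a_{-s}n_ta_s=n_{e^st}$. We write $N=U\times V$ with $V=U^\perp$.

Put $\pi(g)=go$, and fix a left invariant metric on $G$ for which $\pi$ is $1$-Lipschitz. We use the same letter for a point of $X$ and a lift. Let $D_R$ be the closed $R$-neighborhood of $D$, and
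$$K=\{x\in\Omega_+:\pi(x)\in D\},\qquad K'=\{x\in\Omega_+:\pi(x)\in D_1\}.$$
These sets are compact, and $Ka_{-s}\subset K$ for $s\ge0$ by convexity. Implied constants may depend on $\G$. We set
$$\alpha=\min(1,k/2),\qquad\sigma=k-\alpha=\max(k-1,k/2).$$

By restriction of scalars, an arithmetic $\G$ has a finite index subgroup with the following property, which is all that we need:
\begin{equation}\label{int}
\begin{gathered}\text{it acts orthogonally on a Euclidean space $E_0$}\\ \text{and preserves a lattice in $\R^{n+1}\oplus E_0$.}\end{gathered}
\end{equation}
Theorem \ref{unique} for a finite index subgroup implies it for $\G$, so until Section \ref{final} we assume that $\G$ satisfies \eqref{int}.

\begin{lem}\label{closed}
If $S$ is a closed plane, then $\G_S\ba S$ is compact, or convex cocompact with Fuchsian ends. It inherits \eqref{star} and \eqref{int}. There are countably many closed planes.
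\end{lem}
\begin{proof}
By local finiteness $\G_S$ acts cocompactly on $S\cap D_1$. Hence it is convex cocompact with limit set $\partial S\cap\Lambda$, which has at least two points. The hull of this set is $S\cap D$, the complement in $S$ of open half-spaces at mutual distance at least $d_0$. It has non-empty interior in $S$, so the finitely generated group $\G_S$ determines $S$. For \eqref{int}, add to $E_0$ the orthogonal complement of the span of $S$.
\end{proof}

\subsection{Known results}
We use the following theorems, together with the estimate $\#\{\gamma\in\G:d(o,\gamma o)\le\ell\}\asymp e^{\delta\ell}$ \cite{Su}.

\begin{thm}[\cite{Bu,Ro,Wi}]\label{BRW}
For a Zariski dense convex cocompact subgroup of $\SO^\circ(n,1)$, $n\ge2$, every $N$-invariant Radon measure on $\Omega_+$ is a multiple of $\mBR$. This measure is $\SO(n-1)$-invariant, and $(a_{-s})_*\mBR=e^{(n-1-\delta)s}\mBR$.
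\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{Mi}}]\label{miller}
Let $\M$ have Fuchsian ends, $1\le k\le n-2$, and let $\mathcal F^*$ be the set of $x\in X$ such that $P(x)$ meets the interior of $D$. Every ergodic $\SO^\circ(k+1,1)$-invariant Radon measure on $\mathcal F^*$ is the restriction of a Haar measure on a closed orbit $yL$. Up to conjugation by the centralizer of $\SO^\circ(k+1,1)$, the group $L$ lies between $\SO^\circ(d,1)$ and its normalizer, for some $k<d\le n$.
\end{thm}

In particular, consider a $\G$-invariant Radon measure on the space $\mathcal P^*$ of $(k+1)$-planes meeting the interior of $D$. If it gives no mass to planes contained in proper closed planes, it is the restriction of a $G$-invariant measure.

\begin{thm}[\cite{Ho}]\label{ratio}
If $\mu$ is a $U$-ergodic invariant Radon measure, then for a.e. $x$ and all $f_1,f_2\in C_c(X)$ with $\mu(f_2)\ne0$,
$$\int_{|t|\le R}f_1(xu_t)\,dt\Big/\int_{|t|\le R}f_2(xu_t)\,dt\to\mu(f_1)/\mu(f_2)\quad\text{as }R\to\infty.$$
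\end{thm}

In view of Theorem \ref{BRW}, we assume $k\le n-2$ until Section \ref{final}. The boundary hyperplanes of $D$ are then proper closed planes.

\subsection{Distance between planes}
From now on $P$ denotes a $(k+1)$-plane. Let $W_S\subset\R^{n+1}$ be the span of a plane $S$. Each $p\in\bH^n$ defines a Euclidean norm by $\|w\|_p^2=Q(w)+2Q(w,p)^2$, and $\|w\|_{p'}\le e^{d(p,p')}\|w\|_p$. For $p\in P$, let $\dist_p(P,S)$ be the Hilbert-Schmidt norm of the $Q$-orthogonal projection $(W_P,\|\cdot\|_p)\to(W_S^\perp,Q)$. It is at least $\sinh d(p,S)$. When it is small and $\dim S=k+1$, it is comparable to the distance in the Grassmannian defined by $\|\cdot\|_p$. Put
$$\tau_s(x,S)=e^s\dist_{\pi(xa_{-s})}(P(x),S).$$
If $\Pi w$ is the projection of $xw$ to $W_S^\perp$, then
\begin{equation}\label{tau}
\tau_s(x,S)^2=|\Pi e^+|^2+e^{2s}\|\Pi|_{\R^k}\|^2+e^{4s}|\Pi e^-|^2.
\end{equation}
Hence $\tau_s\le\tau_{s+t}\le e^{2t}\tau_s$ for $t\ge0$. The last term of \eqref{tau} vanishes exactly when $x^-\in\partial S$. The last two vanish exactly when $S$ is tangent to $x$.

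Call a vector valued polynomial on $\R^k$ {\it special} if it has the form $c_0+c_1t+|t|^2c_2$ with $c_1$ linear. The special polynomial $q(t)=\Pi(u_te^+)$ satisfies
\begin{equation}\label{poly}
\sup_{|t|\le e^s}|q(t)|\asymp\tau_s(x,S),\qquad|q(t)|\le\tau_0(xu_t,S).
\end{equation}

\begin{lem}\label{sub}
\begin{enumerate}
\item For a non-zero special polynomial $q$ and $\eta>0$,
$$\Leb\{|t|\le R:|q(t)|\le\eta\sup\nolimits_{|t'|\le R}|q(t')|\}\ll\eta^\alpha R^k.$$
\item Let $0<\lambda\le\alpha$, $\ell\ge1$, $p\in P$ and $0\ne w\in W_P$. For any $1$-separated set $F\subset P\cap B(p,\ell)$,
$$\sum_{p'\in F}\|w\|_{p'}^{-\lambda}\ll\ell e^{(k-\lambda)\ell}\|w\|_p^{-\lambda}.$$
The same holds with $\dist_{\cdot}(P,S)$ in place of $\|w\|_{\cdot}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We may take $q$ scalar with largest coefficient of size $1$, $R=1$ and $\eta$ small. The set is empty unless $\max(|c_1|,|c_2|)\gg1$. If $|c_1|\ge4|c_2|$, the derivative of $q$ in the direction $c_1$ is $\gg1$. Otherwise the set lies in $\{\,||t-t_0|^2-c|\ll\eta\}$ for some $c$ and some $|t_0|\le2$. In the unit ball this has measure $O(\eta)$ if $k\ge2$, and $O(\eta^{1/2})$ if $k=1$.

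(2) Let $\|w\|_p=1$. For a frame $z$ at $p$ with $P(z)=P$, the special polynomial $q(t)=Q(w,zu_te^+)$ has size $\asymp1$ on the unit ball. There $\|w\|_{\pi(zu_ta_r)}\gg\max(e^r|q(t)|,e^{-r})$ for $r\ge0$. By (1),
$$\int_{|t|\le1}\|w\|_{\pi(zu_ta_r)}^{-\lambda}dt\ll(1+r)e^{-\lambda r}.$$
The volume of $P$ is $e^{kr}dt\,dr$, and boundedly many such sectors cover $P$. This proves the first claim. For the second, $\dist_{p'}(P,S)^2=\sum\|w_i\|_{p'}^2$, where the $w_i$ are the projections to $W_P$ of an orthonormal basis of $W_S^\perp$.
\end{proof}

The letter $\Y$ will denote a finite union of $\G$-orbits of proper closed planes. Only $O_{\Y,R}(1)$ of its members meet a ball of radius $R$ centered in $D_R$. Define
$$\rho_\Y(P,p)=\max\Big(1,\max_{S\in\Y}\dist_p(P,S)^{-1}\Big),\qquad\rho_\Y(x)=\rho_\Y(P(x),\pi(x)).$$
This is a continuous $\G$-invariant function with values in $[1,\infty]$. Its logarithm is $1$-Lipschitz in $p$.

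\section{Recurrence properties of $U$-orbits}
\subsection{A uniform lower bound for returns}
Set
$$\cN_x(R)=\Leb\{|t|\le R:xu_t\in K\}.$$
The hypothesis \eqref{star} is used only through the next lemma.

\begin{lem}\label{thick}
There is $\beta_0>\sigma$ such that for $x\in K$, $R\ge1$ and $s\ge0$,
$$\cN_x(R)\gg R^{\beta_0},\qquad\cN_{xa_s}(2e^s)\gg e^{\beta_0s}.$$
\end{lem}
\begin{proof}
Identify $P(x)$ with $\R^k\times\R_{>0}$ so that $x^-=\infty$ and $\pi(xu_t)=(t,1)$. The complement of $E=\{t:(xu_t)^+\in\Lambda\}$ is a disjoint union of open balls or half-spaces, which we call holes. As $(0,1)\in D$, some $t_0\in E$ has $|t_0|\le1$.

On a line meeting $E$, the holes cut out gaps. Let two gaps have lengths $g\le g'$ and distance $b$. The half-planes over them are at a distance $d\ge d_0$ given by $\cosh^2(d/2)=(1+b/g)(1+b/g')$. Hence $b\ge\vartheta g$, where $\vartheta=\cosh(d_0/2)-1$. Put
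$$\alpha_0=\log2/\log(2+1/\vartheta),\qquad\beta_0=k-1+\alpha_0.$$
If $d_0\ge2$, then $\vartheta>1/2$ and $\alpha_0>1/2$. So \eqref{star} gives $\beta_0>\sigma$.

We claim that a segment of length $2R$ centered in $E$ contains $\gg R^{\alpha_0}$ points of $E$ which are $1$-separated. This is Newhouse's thickness argument \cite[\S4.2]{PT}. Only gaps of length $>1$ matter, and the claim is clear if none meets the segment. Let $G_0$ be the longest gap meeting it. On one side of $G_0$ there remains a piece of length at least $R$. In this piece let $G_{i+1}$ be the longest gap meeting the part beyond $G_i$. The interval between $G_i$ and $G_{i+1}$ has length at least $\vartheta|G_{i+1}|$. So the intervals $I$ left after deleting all the $G_i$ have total length $\gg R$, and $\sum|I|^{\alpha_0}\gg R^{\alpha_0}$.

Each $I$ which still contains a gap is flanked by gaps at least as long as those it contains. Deleting its longest gap, of length $g$, leaves two intervals of the same kind, of lengths $y,y'\ge\vartheta g$. By the choice of $\alpha_0$ and concavity, $y^{\alpha_0}+y'^{\alpha_0}\ge(y+y'+g)^{\alpha_0}$. Thus $\sum|I|^{\alpha_0}\gg R^{\alpha_0}$ persists when all gaps of length $>1$ have been deleted. Each remaining $I$ contains $\gg\max(1,|I|)$ separated points of $E$, and the claim follows.

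All holes meeting $B(t_0,R)$, except the largest, have diameter at most $2R/\vartheta$. The largest misses some hyperplane through $t_0$. Every line orthogonal to this hyperplane and meeting $B(t_0,R)$ therefore meets $E$ within $O(R)$ of $t_0$. By the claim, $E\cap B(t_0,O(R))$ contains $\gg R^{\beta_0}$ separated points.

The set $\{t:xu_t\notin K\}$ is a union of convex sets at mutual distance at least $d_0$. So its complement, which contains $E$, has measure $\gg1$ in the ball of radius $1/2$ about each of its points. This proves the first bound. The second is the first applied to $xu_{t_0}a_s\in K$.
\end{proof}

Every non-singular $U$-orbit in $\Omega_+$ meets $K$. Otherwise $\partial P(x)-\{x^-\}$ would lie in one component of $\partial\bH^n-\Lambda$, and a boundary hyperplane would be tangent to $x$. In particular $\mu(K)>0$ for generic $\mu$.

\subsection{Renormalization}
For a $U$-invariant Radon measure $\mu$ on $\Omega_+$ and $s\ge0$, put
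$$\mu_s(f)=e^{-ks}\int f(xa_{-s})\,d\mu(x).$$
This measure is $U$-invariant, and is generic if $\mu$ is. The function $e^{ks}\mu_s(K)=\mu(Ka_s)$ is increasing. By Theorem \ref{BRW}, $(\mBR)_s=e^{-\beta s}\mBR$.

Let $f\ge0$ vanish off $K$, and let $R\ge2$. Then
\begin{equation}\label{transfer}
\mu(f)\ll\int_K\int_{|t|\le Re^s}f(za_su_t)\,dt\,d\mu_s(z)\ll R^k\mu(f),
\end{equation}
because by $U$-invariance the middle term equals $\int f(x)\cN_{xa_{-s}}(R)\,d\mu(x)$. Taking $f=1_K$ and using Lemma \ref{thick}, we get
\begin{equation}\label{decay}\mu_s(K)\ll e^{-\beta_0s}\mu(K).\end{equation}
In particular $\beta\ge\beta_0$.

The integral of $1_K(xu_t)/\cN_{xu_t}(R)$ over a set of $t$ of diameter $R$ is at most $1$. By $U$-invariance again, for any $f\ge0$ and $R\ge1$,
\begin{equation}\label{mt}
\int_K\frac1{\cN_x(R)}\int_{|t|\le2R}f(xu_t)\,dt\,d\mu(x)\ll\mu(f).
\end{equation}

\subsection{Non-concentration near closed planes}
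\begin{prop}\label{nonconc}
Let $\mu$ be generic. For a.e. $x$, the point $x^-$ lies on the boundary of no proper closed plane. Moreover
$$\int_K\rho_\Y^\alpha\,d\mu\ll_\Y\mu(K),$$
with a constant independent of $\mu$.
\end{prop}
\begin{proof}
For an integer $s\ge0$ and $0<\eta<1$, let $f_{s,\eta}(x)=1_K(x)\sum\tau_0(x,S)^{-\alpha}$, the sum being over those $S\in\Y$ with $\eta\le e^{-s}\tau_s(x,S)\le1/\eta$. Let $z\in K$. A plane $S$ contributing at a point $za_su_t$, $|t|\le2e^s$, satisfies $\dist_{\pi(z)}(P(z),S)\asymp_\eta1$. There are $O_{\Y,\eta}(1)$ such planes. Lemma \ref{sub}(2), \eqref{transfer} and \eqref{decay} give
$$\sum_s\mu(f_{s,\eta})\ll_{\Y,\eta}\sum_s(1+s)e^{(\sigma-\beta_0)s}\mu(K)\ll\mu(K).$$
If $x\in K$ is non-singular and $x^-\in\partial S$ with $S\in\Y$, then $e^{-s}\tau_s(x,S)$ has a finite positive limit. So $\sum_sf_{s,\eta}(x)=\infty$ for small $\eta$. This proves the first claim. Consequently, for a.e. $x$ we have $e^{-s}\tau_s(x,S)\to\infty$ for all $S\in\Y$. If $\tau_0(x,S)\le1$, this quantity lies in $[1/e,1]$ at some integer $s\ge0$. Hence $\rho_\Y^\alpha\le1+\sum_sf_{s,1/e}$ a.e. on $K$.
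\end{proof}

\section{Growth of planes and limits of large balls}
Fix $0<\lambda_1<\alpha$ and $b_0$ with
$$\sigma<k-\lambda_1<b_0<\beta_0.$$
For $p\in P\cap D_1$, let $\Psi_s^\lambda(P,p)$ be the supremum of $\sum_{p'\in F}\rho_\Y(P,p')^\lambda$ over all $1$-separated sets $F\subset P\cap D_1\cap B(p,s)$. Put $\cV_s=\Psi^0_s$. By convexity, $\Psi^\lambda_{s+1}\ll\Psi^\lambda_s$.

\begin{lem}\label{marg}
For $\lambda\in\{\lambda_1,\alpha\}$,
$$\Psi_s^\lambda\ll_\Y e^{b_0s}\rho_\Y^\lambda+\sum_{0\le j\le s}e^{b_0(s-j)}\cV_j.$$
\end{lem}
\begin{proof}
Consider $\Psi^\lambda_{\ell+1}(P,p)$. There are $O_\Y(1)$ planes $S\in\Y$ with $\dist_p(P,S)\le1$, and we apply Lemma \ref{sub}(2) to each. The other planes contribute $O_{\Y,\ell}(1)$. So for a large $\ell=\ell(\Y)$ we have $\Psi^\lambda_{\ell+1}\le e^{b_0\ell}\rho_\Y^\lambda+O_\Y(1)$.

By convexity, every point of $P\cap D_1\cap B(p,s+\ell)$ is within $\ell+1$ of a maximal separated subset of $P\cap D_1\cap B(p,s)$. Thus $\Psi^\lambda_{s+\ell}\le e^{b_0\ell}\Psi_s^\lambda+O_\Y(\cV_s)$. Now iterate.
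\end{proof}

Let $\beta_*$ be the infimum of those $b\ge\beta$ for which there is $\Y$ with $\cV_s\ll e^{bs}\rho_\Y^{\lambda_1}$ uniformly in $s,P,p$. We will show in Section \ref{growth} that $\beta_*=\beta$. By Lemma \ref{marg}, for each $b>\beta_*$ there is $\Y$ such that
\begin{equation}\label{weighted}
\Psi_s^\lambda\ll_be^{bs}\rho_\Y^\lambda\qquad(\lambda=\lambda_1,\alpha).
\end{equation}

\begin{lem}\label{balls}
Let $p_i\in P_i\cap D_1$, $s_i\to\infty$ and $b_i\to b\ge\beta_0$. Suppose that, at $(P_i,p_i)$,
\begin{enumerate}
\item $\cV_{s_i-t}\ll e^{-b_it}\cV_{s_i}$ for $0\le t\le s_i$;
\item for each $\Y$, $\rho_\Y^{\lambda_1}\ll_\Y e^{-b_is_i}\cV_{s_i}$ for all large $i$.
\end{enumerate}
Let $z_i$ be a frame at $p_i$ with $P(z_i)=P_i$. Then a subsequence of the measures
$$\nu_i(f)=\frac1{\cV_{s_i}}\int_0^{s_i+1}\int_{\SO(k+1)}f(z_iha_r)\sinh^kr\,dh\,dr$$
converges to a generic measure $\mu$ with $\mu_t(K)\ll e^{-bt}$.
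\end{lem}
\begin{proof}
Since geodesics converge exponentially, each point of $P_i\cap D_R\cap B(p_i,s_i+1)$ is within $O_R(1)$ of $P_i\cap D_1\cap B(p_i,s_i)$. So the frames over $D_R$ have $\nu_i$-mass $O_R(1)$. Those over $D_2$ have mass $\gg1$. Hence a subsequence has a non-zero Radon limit $\mu$.

As $\cV_{s_i}\to\infty$, we may omit from $\nu_i$ the range $r\le r_i$, where $r_i\to\infty$ slowly. By convexity, a frame in the support of $\mu$ then has its whole backward ray in some $D_R$, and so lies in $\Omega_+$. For fixed $t$ we have $a_ru_t=h_ra_rg_r$ with $h_r\in\SO(k+1)$ and $g_r\to e$ as $r\to\infty$. Therefore $\mu$ is $U$-invariant.

Let $O\supset K$ be the set of frames over the interior of $D_1$. By lower semicontinuity, Lemma \ref{marg} and the hypotheses,
$$\mu_t(1_O\rho_\Y^{\lambda_1})\ll\liminf_i\Psi^{\lambda_1}_{s_i-t}/\cV_{s_i}\ll_\Y e^{-bt}.$$
By Fatou's lemma, $\liminf_te^{(b-k)t}(1_O\rho_\Y^{\lambda_1})(xa_{-t})<\infty$ for a.e. $x$. If a member of $\Y$ is tangent to $x\in\Omega_+$, then for large $t$ we have $xa_{-t}\in O$ and $\rho_\Y(xa_{-t})\gg_xe^t$. Since $b-k+\lambda_1>0$, such $x$ form a null set.
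\end{proof}

\section{A closing lemma and a Diophantine property}
The lattice in \eqref{int} gives $\operatorname{End}(\R^{n+1}\oplus E_0)$ an integral structure. Let $\Pi_S$ be the projection onto $W_S$ along $W_S^\perp\oplus E_0$. Denote by $\mathcal S(T)$ the set of $(k+1)$-planes $S$ for which there is a rational subspace
$$Z=\R\Pi_S\oplus Z',\qquad Z'\subset\operatorname{End}(W_S^\perp\oplus E_0),$$
whose integer points have covolume at most $T$. Here $Z$ carries the Hilbert-Schmidt norm coming from $\|\cdot\|_p$, $p\in S$, which does not depend on $p$.

The set $\mathcal S(T)$ is $\G$-invariant. The space $Z$ determines $S$: if $\Pi_{S'}\in Z$, it acts on $W_S$ as $0$ or $1$, and $0$ is impossible because $W_{S'}^\perp$ is definite. If $S$ meets a fixed ball, the wedge of an integral basis of $Z$ is an integer vector of norm $O(T)$. So for $T\ge1$,
\begin{equation}\label{count}
\#\{S\in\mathcal S(T):S\cap B(p,R)\ne\emptyset\}\ll_RT^{O(1)}\qquad(p\in D).
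\end{equation}
In particular these planes have locally finite $\G$-orbits.

\begin{lem}[Closing lemma]\label{closing}
There is $c_1\ge1$ such that the following holds for large $\ell$ and $\eta\le e^{-c_1\ell}$. Let $p\in P\cap D$ and $p_1\in B(p,\ell+2)$. Suppose that at least $e^{b_0\ell}$ elements $h\in\G$ satisfy
$$hp_1\in B(p,\ell+2),\qquad\dist_p(P,hP)\le\eta.$$
Then $\dist_p(P,S)\le e^{c_1\ell}\eta$ for some $S\in\mathcal S(e^{c_1\ell})$.
\end{lem}
\begin{proof}
We may assume that $p$ lies in a fixed compact set. The elements $h$ are then integer matrices with entries $O(e^{2\ell})$. Let $\Delta$ be the group they generate and $Z$ its commutant. The space $Z$ is cut out by the integral linear equations $hY=Yh$, which $\Pi_P$ satisfies up to $O(e^{2\ell}\eta)$. Choose a basis of these equations and apply Cramer's rule. We find that $Z$ is spanned by integer vectors of norm $e^{O(\ell)}$, and contains an element $Y$ within $e^{O(\ell)}\eta$ of $\Pi_P$.

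The spectral projection of $Y$ for the eigenvalues near $1$ commutes with $\Delta$, and is also within $e^{O(\ell)}\eta$ of $\Pi_P$. Projecting its image to $\R^{n+1}$, we obtain a $\Delta$-invariant $(k+1)$-plane $S$ with $\dist_p(P,S)\le e^{O(\ell)}\eta$.

Suppose that $\Delta$ is reducible on $W_S$. Then it preserves a plane $S'$ of dimension at most $k$; note that if it fixes a point at infinity, it is cyclic and preserves a geodesic. The projections of the points $hp_1$ to $S'$ lie in one $\G$-orbit, so they are uniformly separated. They also lie in a ball of radius $\ell+2$. Their number is thus $O(\ell e^{(k-1)\ell})$, contradicting $b_0>k-1$.

So $\Delta$ is irreducible on $W_S$. Its non-trivial elements have a simple top eigenvalue, so its commutant on $W_S$ consists of scalars. It is unbounded on $W_S$ and bounded on $W_S^\perp\oplus E_0$, so there are no intertwiners between these spaces. Hence $Z$ has the required form.
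\end{proof}

\begin{lem}\label{dio}
There is $0<\kappa<1/2$ with the following property. If $\mu$ is generic, then for a.e. $x\in K$ and all large $s$,
$$\tau_s(x,S)>e^{\kappa s}\qquad\text{for all }S\in\mathcal S(e^{\kappa s}).$$
\end{lem}
\begin{proof}
For an integer $j\ge1$, let $B_j$ be the set of $x\in K$ for which some $S\in\mathcal S(e^{\kappa j})$ satisfies
$$\tau_0(x,S)\le e^{\kappa j},\qquad e^{(1-\kappa)j}\le\tau_j(x,S)\le e^{(1-\kappa)j+2}.$$
For $z\in K$, the bounds \eqref{count}, \eqref{poly} and Lemma \ref{sub}(1) give
$$\Leb\{|t|\le2e^j:za_ju_t\in B_j\}\ll e^{O(\kappa j)}e^{kj-\alpha(1-2\kappa)j}.$$
By \eqref{transfer} and \eqref{decay}, $\mu(B_j)\ll e^{(\sigma-\beta_0+O(\kappa))j}\mu(K)$. This is summable for small $\kappa$.

Now suppose that $x$ is non-singular and the asserted inequality fails for $s$ and $S$. Since $S$ is not tangent to $x$, \eqref{tau} shows that there is a first integer $j>s$ with $\tau_j(x,S)\ge e^{(1-\kappa)j}$. Then $x\in B_j$. The Borel-Cantelli lemma finishes the proof.
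\end{proof}

\section{Window theorem and additional invariance}
In this section $\mu$ is an ergodic generic measure with $\mu(K)=1$, and we assume that
\begin{equation}\label{extremal}
\mu_s(K)\ll_\e e^{-(\beta_*-\e)s}\qquad\text{for every }\e>0.
\end{equation}
We write $\E$ for integration over $K$. By \eqref{transfer} and Proposition \ref{nonconc} applied to $\mu_s$, for $0\le\lambda\le\alpha$,
\begin{equation}\label{inverse}
\E\,\frac{\rho_\Y(xa_{-s})^\lambda}{\cN_x(e^s)}\ll\int_K\rho_\Y^\lambda\,d\mu_s\ll_{\Y,\e}e^{-(\beta_*-\e)s}.
\end{equation}

\subsection{Window theorem}
For $L\ge1$ and $j\ge1$, set
$$F_j=\{x\in K:\cN_x(e^{jL})<e^{b_0L}\cN_x(e^{(j-1)L})\}.$$

\begin{thm}[Window theorem]\label{window}
For every $\theta>0$ and all sufficiently large $L$,
$$\limsup_{J\to\infty}\frac1J\sum_{j=1}^J\mu(F_j)<\theta.$$
\end{thm}
\begin{proof}
Let $b=\beta_*+\e$, choose $\Y$ as in \eqref{weighted}, and put
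$$Z_j^\lambda(x)=\log\frac{\cN_x(e^{jL})}{\cN_x(e^{(j-1)L})}+\lambda\log\frac{\rho_\Y(xa_{-(j-1)L})}{\rho_\Y(xa_{-jL})}.$$
Let $\lambda\in\{\lambda_1,\alpha\}$. By $U$-invariance,
$$\E\,e^{Z_j^\lambda}=\int_K\int_{|t|\le e^{jL}}\frac{1_K(yu_t)}{\cN_{yu_t}(e^{(j-1)L})}\,\frac{\rho_\Y(yu_ta_{-(j-1)L})^\lambda}{\rho_\Y(yu_ta_{-jL})^\lambda}\,dt\,d\mu(y).$$
Put $p=\pi(ya_{-jL})$, and cut the inner integral into cubes of diameter $e^{(j-1)L}$. A cube containing some $t$ with $yu_t\in K$ contributes $\ll\rho_\Y(P(y),p')^\lambda/\rho_\Y(P(y),p)^\lambda$, where $p'=\pi(yu_ta_{-(j-1)L})$. These points lie in $D\cap B(p,L+O(1))$, with boundedly many in each unit ball. So $\E\,e^{Z_j^\lambda}\ll_\e e^{bL}$ by \eqref{weighted}, and $\E\,(Z_j^\lambda-bL)_+=O_\e(1)$.

On the other hand, the sum of the $Z_j^\lambda$ telescopes. By \eqref{inverse} and Jensen's inequality, $\sum_{j\le J}\E Z_j^\lambda\ge(\beta_*-\e)JL-O_\e(1)$. Therefore
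$$\frac1J\sum_{j\le J}\E|Z_j^\lambda-bL|\le2\e L+O_\e(1).$$
Since $Z_j^0$ is a fixed affine combination of $Z_j^{\lambda_1}$ and $Z_j^\alpha$, the same average for $\lambda=0$ is $O(\e L)+O_\e(1)$. On $F_j$ we have $|Z_j^0-bL|\ge(\beta_0-b_0)L$. Take $\e$ small and then $L$ large.
\end{proof}

\subsection{Additional invariance}
\begin{thm}\label{extra}
The measure $\mu$ is invariant under a one-parameter subgroup of $V$.
\end{thm}
\begin{proof}
Let $V_\mu$ be the closed group of $v\in V$ which preserve $\mu$ up to a scalar. In Steps 1--4 we assume that $V_\mu$ is discrete and reach a contradiction.

\smallskip
\noindent{\bf Step 1: good scales.}
Fix $\tau_*>0$ small compared with $1$ and with the length of any non-trivial element of $V_\mu$. Let $\theta>0$ be small, to be chosen in Step 4. Take $L\ge1/\theta$ as in Theorem \ref{window}, so large that $\theta^{-1}e^{(\sigma-b_0)L}$ is very small.

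Choose a compact set $K_1\subset K'$ of points satisfying Theorem \ref{ratio}, with $\mu(K'-K_1)\le\theta$. As $V$ commutes with $U$, we have
\begin{equation}\label{disjoint}K_1v\cap K_1=\emptyset\qquad\text{for }v\in V-V_\mu.\end{equation}
With $R=e^{jL}$, call $x\in K$ {\it $j$-good} if $\cN_x(2R)\le\theta^{-1}\cN_x(R)$ and
$$\Leb\{|t|\le2R:xu_t\in F_j\cup(K'-K_1)\}\le\tfrac1{10}\cN_x(R).$$
By \eqref{mt}, the other points of $K$ have measure $\ll\theta+\mu(F_j)$.

\smallskip
\noindent{\bf Step 2: orbits do not separate at good scales.}
For $x,y\in G$, let $\tau_s(x,y)$ be the larger of $\tau_s(x,P(y))$ and $\tau_s(y,P(x))$. We claim that there are $r>0$ and $j_0$ with the following property. If $j\ge j_0$, $s=jL$, and $x,y\in G$ project to $j$-good points, then
\begin{equation}\label{nosep}
d(xa_{-s},ya_{-s})\le r,\quad\tau_s(x,y)\le\tau_*\quad\Longrightarrow\quad\tau_{s+L}(x,y)\le\tau_*.
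\end{equation}

Suppose that this fails. Then $\tau:=\tau_s(x,y)\in[e^{-2L}\tau_*,\tau_*]$. Put $R=e^s$; by symmetry we may assume $\cN_y(R)\le\cN_x(R)$. Let $H=\SO^\circ(k+1,1)\times\SO(n-1-k)$, and let $\mathfrak r\simeq\R^{k+2}\otimes V$ be the invariant complement of its Lie algebra. Write
$$ya_{-s}=xa_{-s}\exp(w)h,\qquad w\in\mathfrak r,\quad|w|\asymp\tau/R,\quad h\in H,\quad d(h,e)\ll r.$$
For $|t|\le R$ there is $t'$ with $hu_{t'/R}=u_{t/R}h'$, where $h'\in H$ preserves $\R e^+$ and $d(h',e)\ll r$. The map $t/R\mapsto t'/R$ is a M\"obius map close to the identity. So $|t'|\le2R$, and $t\mapsto t'$ has Jacobian at least $1/2$. Now
$$yu_{t'}=xu_t\exp\big(\operatorname{Ad}(a_{-s}u_{-t/R})w\big)\,a_{-s}h'a_s.$$
Conjugation by $a_{-s}$ does not expand $h'$. In $\mathfrak r$ it expands only the Lie algebra of $V$, by the factor $R$. Hence
\begin{equation}\label{shear}
yu_{t'}=xu_t\,n_{q(t)}\,g_t,\qquad d(g_t,e)\ll r+1/R,
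\end{equation}
where $q$ is a $V$-valued special polynomial with $\sup_{|t|\le R}|q|\asymp\tau$.

By Lemma \ref{sub}(1), applied to a neighborhood of the set $\{|t|\le R:|q(t)|\le e^{-L}\tau\}$, this set is covered by $O(e^{\sigma L})$ cubes of diameter $Re^{-L}$. Suppose such a cube contains some $|t|\le R$ with $xu_t\in K-F_j$. Then the return times to $K$ in that cube have measure at most
$$\cN_{xu_t}(Re^{-L})\le e^{-b_0L}\cN_x(2R)\le\theta^{-1}e^{-b_0L}\cN_x(R).$$
By the choice of $L$, these cubes together carry at most $\cN_x(R)/10$. The times with $xu_t\in F_j\cup(K'-K_1)$ or $yu_{t'}\in K'-K_1$ have measure at most $3\cN_x(R)/10$.

So some $|t|\le R$ satisfies $xu_t\in K\cap K_1$, $|q(t)|\ge e^{-3L}\tau_*$ and $yu_{t'}\notin K'-K_1$. By \eqref{shear}, $yu_{t'}\in K'$, and hence $yu_{t'}\in K_1$. But by \eqref{disjoint} the compact sets $K_1$ and $K_1\{n_v\in V:e^{-3L}\tau_*\le|v|\le O(\tau_*)\}$ are disjoint. For $r$ small and $j_0$ large this contradicts \eqref{shear}, proving \eqref{nosep}.

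\smallskip
\noindent{\bf Step 3: counting orbit pieces.}
Let $b=\beta_*+\theta$, choose $\Y$ as in \eqref{weighted}, and write $\rho=\rho_\Y$. Let $I$ be a large integer, depending on $r$ and $\theta$. For non-singular $x$, \eqref{tau} and the local finiteness of $\Y$ show that $e^{-s}\rho(xa_{-s})$ decreases to $0$. Let $E$ be the set of $x\in K$ such that:
\begin{itemize}
\item $x$ is $j$-good for all but at most $\sqrt\theta J$ of the indices $j\le J$;
\item $\rho(x)\le M$, and $\rho(xa_{-s})\le e^{s-2IL}$ for all $s\ge j_0L$.
\end{itemize}
Take $M$ and $j_0\ge I$ large. By Theorem \ref{window}, $\mu(K-E)\ll\sqrt\theta$ for all large $J$. We take $J\in j_0+I\mathbb N$, and lift $E$ injectively to a subset $\tilde E$ of a fixed compact subset of $G$.

A {\it cluster of level $j$} is a set $C\subset\tilde E$ such that $Ca_{-jL}$ has diameter at most $1$ and $\tau_{jL}(x,y)\le\tau_*$ for all $x,y\in C$. Its {\it weight} is $\inf_{x\in C}\rho(xa_{-jL})^\alpha\ge1$. We claim that for large $J$,
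\begin{equation}\label{clusters}
\tilde E\text{ is a union of at most }e^{(\beta_*+O(\sqrt\theta))JL}\text{ clusters of level }J.
\end{equation}

At the cost of a factor $2^J\le e^{\theta JL}$, we may assume that all points have the same set of good indices. We start with clusters of level $j_0$, whose total weight is bounded independently of $J$. Let $C$ be a cluster of level $j$. Choose $x\in C$ which realizes its weight up to a factor $2$, and put $p=\pi(xa_{-jL})$.

For $y\in C$, the point $\pi(ya_{-(j+I)L})$ lies in $D\cap B(p,IL+1)$. At that point $P(y)$ is within $e^{(I-j)L}\le1$ of $P(x)$. So the point is within $2$ of an element $p'$ of a fixed maximal separated subset of $P(x)\cap D_1\cap B(p,IL+2)$. By the definition of $E$, the error $e^{(I-j)L}$ is at most $1/\rho(ya_{-(j+I)L})$. The triangle inequality therefore gives
$$\rho(ya_{-(j+I)L})\ll\rho(P(x),p').$$

Partition $C$ according to $p'$. Divide each part into $O_r(1)$ pieces on which $d(ya_{-s},y'a_{-s})\le r$ for all $s\in[jL,(j+I)L]$. This number is independent of $I$: it suffices to control the two ends of the interval, because the matrix entries of $a_sga_{-s}-e$ are monotone in $s$.

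Now go through the indices $i=j,\dots,j+I-1$. If $i$ is good, \eqref{nosep} shows that $\tau_{(i+1)L}\le\tau_*$ on each piece. If not, we have $\tau_{(i+1)L}\le e^{2L}\tau_*$, and we restore the bound $\tau_*$ by dividing each piece into $e^{O(L)}$ parts. We end with clusters of level $j+I$. By \eqref{weighted}, the total weight has been multiplied by $O_{r,\theta}(e^{bIL})$, and by a further $e^{O(L)}$ for each bad index. We choose $I$ so that the implied constant is at most $e^{\theta IL}$. Iterating gives \eqref{clusters}.

\smallskip
\noindent{\bf Step 4: closing.}
Put $s=JL$, $\ell=\kappa s/(c_1+3)$ and $R=e^{s+\ell}$. By \eqref{mt} and \eqref{inverse}, if $\theta$ is small and $J$ is large, a set of $x\in K$ of measure at least $1/2$ satisfies
$$\Leb\{|t|\le R:xu_t\in E\}\ge\tfrac12\cN_x(R)\ge R^{\beta_*-\theta}.$$
Lift such an $x$ to $G$. For each of these $t$ there is $\gamma\in\G$ with $\gamma xu_t\in\tilde E$, and each $\gamma$ accounts for a set of $t$ of measure $O(1)$. By \eqref{clusters}, a single cluster contains points $\gamma_ixu_{t_i}$ for at least $e^{\beta_*\ell-O(\sqrt\theta)s}$ distinct $\gamma_i$. We choose $\theta$ so that this exceeds $e^{b_0\ell}$.

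Let $p=\pi(xa_{-s-\ell})$, $p_i=\pi(xu_{t_i}a_{-s})$ and $h_i=\gamma_i^{-1}\gamma_1$. Then $d(p,p_i)\le\ell+1$. By the definition of a cluster,
$$d(h_ip_1,p_i)\le1,\qquad\dist_{p_i}(P(x),h_iP(x))\le e^{-s}.$$
Lemma \ref{closing}, with $\eta=e^{\ell+1-s}$, yields $S\in\mathcal S(e^{\kappa s})$ with $\tau_{s+\ell}(x,S)\le e^{\kappa s}$. This holds on a set of measure at least $1/2$ for arbitrarily large $s$, contradicting Lemma \ref{dio}.

\smallskip
\noindent{\bf Step 5: from quasi-invariance to invariance.}
Thus $V_\mu$ contains a one-parameter group $V'$, and $UV'$ scales $\mu$ by a character. Suppose the character is non-trivial. Then $\mu(K'g^{-1})$ decays exponentially as $g\to\infty$ in some open cone of $UV'$. Apply the Borel-Cantelli lemma along a fine lattice. For a.e. $x$ we find a translate of an open convex cone on which $xg\notin K$, and hence $(xg)^+\notin\Lambda$. This connected unbounded set lies in one component of $\partial\bH^n-\Lambda$, so $x^-$ is on the boundary of that component. This contradicts Proposition \ref{nonconc}.
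\end{proof}

\section{The growth rate of generic planes}\label{growth}
We prove Theorem \ref{unique} by downward induction on $k$. In this section we assume it in dimension $k+1$.

\subsection{The upper bound}
\begin{prop}\label{upper}
An ergodic generic measure satisfying \eqref{extremal} is a multiple of $\mBR$. Moreover $\beta_*=\beta$.
\end{prop}
\begin{proof}
By Theorem \ref{extra}, such a measure is invariant under a $(k+1)$-dimensional group $UV'$, which is conjugate under $\SO(n-1-k)$ to the standard one. Points singular for $UV'$ are singular for $U$. So the induction hypothesis gives the first claim.

Suppose $\beta_*>\beta$. Let $\beta<b_i\uparrow\beta_*$ strictly, and let $\Y_i$ increase to the set of all proper closed planes. By the definition of $\beta_*$, there are $(P_i,p_i)$ and $s_i'$ with $\cV_{s_i'}>i\,e^{b_is_i'}\rho_{\Y_i}^{\lambda_1}$. Choose $s_i\in[0,s_i']$ maximizing $e^{-b_is}\cV_s$ up to a factor $2$. Then $s_i\to\infty$, and Lemma \ref{balls} gives a generic $\mu$ with $\mu_t(K)\ll e^{-\beta_*t}$.

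For every $\e>0$, the sum $\sum_{t\in\mathbb N}e^{(\beta_*-\e)t}\mu_t(K)$ is finite. Hence almost every ergodic component of $\mu$ is generic and satisfies \eqref{extremal}. So $\mBR$ satisfies \eqref{extremal}, which forces $\beta_*\le\beta$.
\end{proof}

\subsection{A random walk along planes}
Fix $0\le\varphi\in C_c(\bH^n)$ with $\sum_\gamma\varphi(\gamma^{-1}p)=1$ on $D$, and put $\chi(P)=\int_{P\cap D}\varphi$. Let $\mathcal P$ be the compact space of $(k+1)$-planes meeting $D\cap\operatorname{supp}\varphi$. For large $\ell$, set $\G_\ell=\{\gamma:d(o,\gamma o)\le\ell\}$ and
$$\deg P=\sum_{\gamma\in\G_\ell}\chi(\gamma^{-1}P),\qquad\mathsf p(P,\gamma)=\frac{\chi(\gamma^{-1}P)}{\deg P}.$$
For $P\in\mathcal P$, $\deg P$ is at least the volume of $P\cap D\cap B(o,\ell-O(1))$, which is $\gg e^{\beta_0\ell}$ by Lemma \ref{thick}. These functions are continuous at every plane not contained in $\partial D$.

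Define a Markov chain on $\mathcal P$ by $P_{j+1}=\gamma_j^{-1}P_j$, where $\gamma_j\in\G_\ell$ has law $\mathsf p(P_j,\cdot)$. Put $g_j=\gamma_0\cdots\gamma_{j-1}$, and let $p_j$ be the point of $P_0$ nearest to $g_jo$. Both $p_j$ and $g_jo$ are within $O(1)$ of $P_0\cap D$. Since $\beta_0>\sigma$, Lemma \ref{sub}(2) shows that for $\ell$ large and any starting plane,
\begin{equation}\label{expand}
\E\|w\|_{p_j}^{-\alpha}\le2^{-j}\|w\|_{p_0}^{-\alpha}\qquad(0\ne w\in W_{P_0}).
\end{equation}
As in Lemma \ref{marg}, we get $\E\rho_\Y(P_0,p_j)^\alpha\le O_\Y(2^{-j})\rho_\Y(P_0,p_0)^\alpha+O_{\Y,\ell,j}(1)$. Iterating this for one large $j$ gives
\begin{equation}\label{tight}
\E\rho_\Y(P_0,p_j)^\alpha\ll_{\Y,\ell}(3/4)^j\rho_\Y(P_0,p_0)^\alpha+1.
\end{equation}
Let $dP$ be a $G$-invariant measure on planes, and let $m_*$ be the probability measure proportional to $\chi(P)\deg P\,dP$.

\begin{prop}\label{stiff}
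Let $m$ be a stationary probability measure giving no mass to planes contained in proper closed planes. Then $m=m_*$.
\end{prop}
\begin{proof}
We may assume that $m$ is ergodic. Consider the stationary chain indexed by $\mathbb Z$, with $g_{-j}=\gamma_{-1}^{-1}\cdots\gamma_{-j}^{-1}$. Write $\mathsf H$ for entropy and $\mathsf I$ for mutual information. Put $\omega=(\gamma_j)_{j\ge0}$ and
$$h=\mathsf H(\gamma_{-1}\mid\omega),\qquad h_+=\mathsf H(\gamma_0\mid P_0),\qquad h_-=\mathsf H(\gamma_{-1}\mid P_0).$$
Thus $h$ is the entropy of the process $(\gamma_j)$. The main point is to show that $h_-\ge h_+$.

By Kingman's theorem $d(o,g_{\pm j}o)/j$ tends to a constant $v$, and $v>0$ by \eqref{expand}. The steps are bounded, so $g_jo$ converges to a point $\xi=\xi(\omega)\in\partial P_0$ and stays within $o(j)$ of the ray to $\xi$ \cite{Ka}. Let $T$ be the tangent space to $\partial P_0$ at $\xi$.

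We first note that $T$ and $\gamma_{-1}$ are independent given $\omega$. This is a case of Ledrappier's invariance principle \cite{Le}. Since $\G$ acts conformally on $\partial\bH^n$, we can measurably trivialize the bundle of tangent $k$-spaces so that $\G$ acts on its fibers through $\operatorname O(n-1)$. Fix an invariant Hilbert norm on the measures on the fiber, such as a negative Sobolev norm. By stationarity, the law of $T$ given $(\gamma_{-1},\omega)$ has the same mean square norm as its conditional expectation, the law of $T$ given $\omega$. So the two laws coincide. For $\zeta_J=(\gamma_{-J},\dots,\gamma_{-1})$, the chain rule now gives
\begin{equation}\label{e1}\mathsf H(\zeta_J\mid\omega,T)=Jh.\end{equation}

Run a second forward walk from $P_0$, independent of everything else given $P_0$. Let $\omega'_J$ be its first $J$ steps and $g'_J$ their product. Use the upper half-space model with $\xi=\infty$ and $o$ at height $1$. For a null vector $w$ representing $\xi$, the height of $p$ is proportional to $\|w\|_p^{-1}$. By \eqref{expand} the height of $g'_Jo$ tends to $0$. The second walk therefore does not converge to $\xi$, and this height is $e^{-vJ+o(J)}$.

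The vertical plane $\hat P$ through $g_J'o$ parallel to $T$ is determined by $(\omega,T,\omega'_J)$. It is within Euclidean distance $e^{-vJ+o(J)}$ of $P_0$. For $j\le J$, the point $g_{-j}o$ has height at least $e^{-vj-o(J)}$. Hence, for fixed $\e>0$, the distance from $g_{-j}^{-1}\hat P$ to $P_{-j}$ tends to $0$ almost surely, uniformly in $j\le(1-\e)J$.

Choose a uniformly continuous probability kernel $\mathsf q$ from planes to $\G_\ell$, bounded away from $0$, with $-\E\log\mathsf q(P_0,\gamma_{-1})\le h_-+\e$. For $j\le(1-\e)J$,
$$\mathsf H(\gamma_{-j-1}\mid\zeta_j,\omega,T,\omega'_J)\le-\E\log\mathsf q(g_{-j}^{-1}\hat P,\gamma_{-j-1})\le h_-+\e+o(1).$$
Summing over $j$ and letting $\e\to0$, we obtain $\mathsf H(\zeta_J\mid\omega,T,\omega_J')\le Jh_-+o(J)$. Together with \eqref{e1}, this gives
\begin{align*}
J(h-h_-)-o(J)&\le\mathsf I(\zeta_J;\omega'_J\mid\omega,T)\\
&\le\mathsf H(\omega'_J)-\mathsf H(\omega'_J\mid P_0)=J(h-h_+)+o(J).
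\end{align*}
So $h_-\ge h_+$.

By stationarity,
$$-\E\log\mathsf p(P_0,\gamma_{-1}^{-1})=\E\log\deg P_0-\E\log\chi(P_{-1})=h_+.$$
The left side is at least $h_-$, with equality only if $\mathsf p(P_0,\cdot)$ is the conditional law of $\gamma_{-1}^{-1}$. Thus $(P_0,\gamma_0)$ and $(P_1,\gamma_0^{-1})$ have the same law.

Let $\mathcal O=\{P\in\mathcal P^*:\chi(P)>0\}$. We have shown that each $\gamma\in\G_\ell$ preserves the Radon measure $m/(\chi\deg)$ on $\mathcal O$, as a map from $\mathcal O\cap\gamma^{-1}\mathcal O$ to $\mathcal O\cap\gamma\mathcal O$. The same then holds for every $\gamma\in\G$: following a geodesic in $P\cap D$, we can factor $\gamma$ into elements of $\G_\ell$ with all intermediate planes in $\mathcal O$. So this measure extends to a $\G$-invariant Radon measure on $\G\mathcal O=\mathcal P^*$. By Theorem \ref{miller} it is proportional to $dP$.
\end{proof}

\subsection{The lower bound}
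\begin{prop}\label{lower}
For every $\e>0$ there is $\Y$ with the following property. For every $M$, all sufficiently large $s$, and all $z\in K$ with $\rho_\Y(z)\le M$,
$$\cN_{za_s}(se^s)\ge e^{(\beta-\e)s}.$$
\end{prop}
\begin{proof}
Suppose that this fails for some $0<\e<\beta$. Let $\Y_i$ increase to the set of all proper closed planes. There are counterexamples $(z_i,s_i)$ with $s_i\to\infty$ and $\log\rho_{\Y_i}(z_i)=o(s_i)$. We drop the index $i$, and lift $z$ so that $\pi(z)\in\operatorname{supp}\varphi$. Run the walk from $P_0=P(z)$ for $J=\lfloor s/\ell\rfloor$ steps. We estimate $\mathsf H=\mathsf H(\gamma_0,\dots,\gamma_{J-1})$ in two ways.

By \eqref{tight}, any limit of the averaged laws of $P_0,\dots,P_{J-1}$ gives no mass to planes contained in proper closed planes. It is therefore stationary, and equals $m_*$ by Proposition \ref{stiff}. In polar coordinates one sees that $\int(\int_Pf)(\int_Pf')\,dP$ is proportional to $\iint f(p)f'(p')\sinh^{k-n+1}d(p,p')\,dp\,dp'$. Hence
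$$\int\chi(P)\deg P\,dP\gg e^{(k-n+1)\ell}\,\#\G_\ell\gg e^{\beta\ell}.$$
By the convexity of $y\log y$, we get $\int\log\deg P\,dm_*\ge\beta\ell-O(1)$. Each step has conditional entropy at least $\log\deg P_j-O(1)$, so
\begin{equation}\label{Hlow}\mathsf H\ge(\beta-O(1/\ell))s-o(s).\end{equation}

Now use coordinates on $P_0$ with $z^-=\infty$ and $\pi(z)=(0,1)$, and let $y_j$ be the height of $p_j$. By \eqref{expand}, $\sum_jy_j\le\sqrt s$ with probability $1-o(1)$. On this event the horizontal coordinate of $p_J$ is $O_\ell(\sqrt s)$, and $y_J\asymp e^{-u}$ for an integer $u$ with $-\log s\le u\le s$.

Let $B(u)$ be the number of possible $g_J$ on this event, for a given $u$. Each $g_Jo$ is within $O(1)$ of a point of $P_0\cap D$ at distance at most $u+O(\log s)$ from $\pi(z)$. So Proposition \ref{upper} gives $B(u)\le e^{(\beta+\e')u+o(s)}$ for any fixed $\e'>0$. By Lemma \ref{thick}, each such point also accounts for an amount $\gg1$ of $\cN_{za_s}(se^s)$, with bounded overlap. Hence $B(u)\ll e^{(\beta-\e)s}$.

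The height function $y$ satisfies Harish-Chandra's bound
$$\int_{P_0\cap B(p,\ell)}y^{k/2}\ll\ell e^{k\ell/2}y(p)^{k/2}.$$
Apply it $J$ times, going backward from $p_J$. It follows that at most $(O(\ell)e^{k\ell/2})^Je^{-ku/2}$ words of positive probability have a given product $g_J$. The complementary event contributes $o(s)$ to the entropy. Therefore
$$\mathsf H\le\max_u\Big[\min\big((\beta+\e')u,(\beta-\e)s\big)+\frac k2(s-u)\Big]+O\Big(\frac{\log\ell}\ell\Big)s+o(s).$$
As $\beta>k/2$, the bracket is largest at $u=(\beta-\e)s/(\beta+\e')$. There it is at most $\big(\beta-(1-\frac k{2\beta})\e+\e'\big)s$. For $\e'$ small and $\ell$ large this contradicts \eqref{Hlow}.
\end{proof}

\section{Classification of ergodic measures and equidistribution}\label{final}
\subsection{Proof of Theorem \ref{unique}}
The case $k=n-1$ is Theorem \ref{BRW}. Let $k\le n-2$ and assume the theorem for $k+1$. It suffices to treat an ergodic generic measure $\mu$. Given $\e>0$, take $\Y$ as in Proposition \ref{lower}. By Proposition \ref{nonconc} there is $M$ such that, for every $s$, at least half of the mass of $\mu_s|_K$ lies in $\{\rho_\Y\le M\}$. By \eqref{transfer} with $R=s$,
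$$e^{(\beta-\e)s}\mu_s(K)\ll s^k\mu(K)\qquad\text{for large }s.$$
Since $\beta_*=\beta$, this proves \eqref{extremal}. Proposition \ref{upper} shows that $\mu$ is a multiple of $\mBR$. \qed

\subsection{Proof of Theorem \ref{main}}
The group $\G$ acts properly discontinuously on $\partial\bH^n-\Lambda$. Hence the $U$-orbits in $X-\Omega_+$ are closed, and an ergodic measure there is carried by one of them. So suppose that $\mu$ is carried by $\Omega_+$.

Let $S$ be a closed plane, of least dimension $d$, such that a set of $x$ of positive measure has a $\G$-translate of $S$ tangent to it. We allow $S=\bH^n$. By ergodicity this set is conull. For each $x$ only finitely many translates $S'$ are tangent to $x$, since each passes within distance $1$ of $\pi(xa_{-s})\in D_1$ for all large $s$. The planes $x^{-1}S'$ are $U$-invariant. So the finite set $\{x^{-1}S'\}$ is a $U$-invariant function of $x$, and is a.e. constant.

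The group $V\rtimes\SO(n-1-k)$ centralizes $U$, preserves tangency, and acts transitively on the $d$-planes tangent to the identity frame. After translating $\mu$ by one of its elements and choosing an orientation of $S$, we may assume that $\mu$ is carried by $X_S$.

The image of $\mu$ in the frame bundle of $\G_S\ba S$ is a $U$-ergodic Radon measure. A plane in $S$ which is closed for $\G_S$ is closed for $\G$, so the image is generic by the minimality of $d$. It is therefore a multiple of the BR measure. This follows from Theorem \ref{BRW} if $d=k+1$, from the theorems of Ratner and Shah \cite{Ra,Sh} if $\G_S\ba S$ is compact, and from Lemma \ref{closed} and the proof of Theorem \ref{unique} otherwise.

The average of $\mu$ over $\SO(n-d)$ is the invariant lift of this image. By uniqueness of the ergodic decomposition, any two ergodic lifts differ by an element of $\SO(n-d)$.

Finally, let $N_d=N\cap\SO^\circ(d,1)$. The group $AN_d$ permutes the ergodic lifts up to scalars, and commutes with the transitive action of $\SO(n-d)$ on them. It thus acts through a continuous homomorphism to a compact group. Each element of $N_d$ has $A$-conjugates tending to $e$, and so acts trivially. Since $N_d$ preserves the image of $\mu$, it preserves $\mu$. \qed

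\subsection{Proof of Corollary \ref{equi}}
Here constants may depend on $(P,p)$. We claim that
\begin{equation}\label{regular}\cV_{s-t}(P,p)\ll e^{-\beta_0t}\cV_s(P,p)\qquad(0\le t\le s).\end{equation}

First, $\cV_s$ changes by a bounded factor if $D_1$ is replaced by $D$. Indeed, a point of $P\cap(D_1-D)$ is separated from $p$ by a boundary hyperplane $\Sigma$. Reflect it within $P$ across $P\cap\Sigma$. This keeps its distance to $\Sigma$ and does not increase its distance to $p$. Then move it a bounded distance toward $P\cap\Sigma$, until it is within $d_0/3$ of $\Sigma$ and hence in $D$. The resulting map sends boundedly many separated points into any unit ball.

Next, fix distinct points $\xi_1,\xi_2\in\partial P\cap\Lambda$. From any point of $P$, one of the rays to $\xi_1,\xi_2$ passes within $O(1)$ of $p$. So for some frame $z$ at $p$ with $P(z)=P$ and $z^-\in\{\xi_1,\xi_2\}$, there are $\gg\cV_{s-t}$ separated points $\pi(zu_wa_r)\in D$ with $|w|\ll1$ and $-O(1)\le r\le s-t$. By Lemma \ref{thick}, each gives $\gg e^{\beta_0t}$ separated points $\pi(zu_{w'}a_{r+t})\in D$ with $|w'-w|\le2e^{-r}$. These lie in $B(p,s+O(1))$ and overlap boundedly, which proves \eqref{regular}.

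Since $\rho_\Y(P,p)<\infty$ for every $\Y$, Lemma \ref{balls} applies with $b_i=\beta_0$ to any sequence $s_i\to\infty$. By Theorem \ref{unique}, the limit is a positive multiple of $\mBR$. Projecting to $\M$ gives the corollary. \qed

\subsection{Proof of Remark \ref{rem}(2)}
If such an infinite sequence $S_j$ exists, then $\M$ is arithmetic \cite[Theorem 1.1]{Mi}. Take $k=d-1$. By maximality, for any $\Y$ the plane $S_j$ lies in no member of $\Y$ once $j$ is large. The critical exponent of $\G_{S_j}$ is the exponential growth rate of $\cV_s(S_j,p)$. By Propositions \ref{upper} and \ref{lower}, it tends to $\beta=\delta-(n-d)$. \qed

\begin{thebibliography}{MMO}
\bibitem[AHL]{AHL} N. Alon, S. Hoory and N. Linial. The Moore bound for irregular graphs. {\em Graphs Combin.} 18 (2002).
\bibitem[Bu]{Bu} M. Burger. Horocycle flow on geometrically finite surfaces. {\em Duke Math. J.} 61 (1990).
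\bibitem[DM]{DM} S. G. Dani and G. Margulis. Limit distributions of orbits of unipotent flows and values of quadratic forms. {\em Adv. Soviet Math.} 16 (1993).
\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis and A. Venkatesh. Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces. {\em Invent. Math.} 177 (2009).
\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. {\em Ann. of Math.} 147 (1998).
\bibitem[Ho]{Ho} M. Hochman. A ratio ergodic theorem for multiparameter non-singular actions. {\em J. Eur. Math. Soc.} 12 (2010).
\bibitem[Ka]{Ka} V. Kaimanovich. Lyapunov exponents, symmetric spaces and a multiplicative ergodic theorem for semisimple Lie groups. {\em J. Soviet Math.} 47 (1989).
\bibitem[Le]{Le} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. {\em Lecture Notes in Math.} 1186 (1986).
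\bibitem[LY]{LY} F. Ledrappier and L.-S. Young. The metric entropy of diffeomorphisms II. {\em Ann. of Math.} 122 (1985).
\bibitem[LO]{LO} M. Lee and H. Oh. Orbit closures of unipotent flows for hyperbolic manifolds with Fuchsian ends. {\em Geom. Topol.} 28 (2024).
\bibitem[Li]{Li} E. Lindenstrauss. Invariant measures and arithmetic quantum unique ergodicity. {\em Ann. of Math.} 163 (2006).
\bibitem[LM]{LM} E. Lindenstrauss and A. Mohammadi. Polynomial effective density in quotients of $\bH^3$ and $\bH^2\times\bH^2$. {\em Invent. Math.} 231 (2023).
\bibitem[MT]{MT} G. Margulis and G. Tomanov. Invariant measures for actions of unipotent groups over local fields on homogeneous spaces. {\em Invent. Math.} 116 (1994).
\bibitem[MS]{MS} F. Maucourant and B. Schapira. On topological and measurable dynamics of unipotent frame flows for hyperbolic manifolds. {\em Duke Math. J.} 168 (2019).
\bibitem[MMO]{MMO} C. McMullen, A. Mohammadi and H. Oh. Horocycles in hyperbolic 3-manifolds. {\em Geom. Funct. Anal.} 26 (2016).
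\bibitem[Mi]{Mi} N. Miller. Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds. Preprint, arXiv:2610.23594.
\bibitem[Ml]{Ml} J. Millson. On the first Betti number of a constant negatively curved manifold. {\em Ann. of Math.} 104 (1976).
\bibitem[MO1]{MO1} A. Mohammadi and H. Oh. Ergodicity of unipotent flows and Kleinian groups. {\em J. Amer. Math. Soc.} 28 (2015).
\bibitem[MO2]{MO2} A. Mohammadi and H. Oh. Isolations of geodesic planes in the frame bundle of a hyperbolic 3-manifold. {\em Compos. Math.} 159 (2023).
\bibitem[Oh1]{Oh1} H. Oh. Dynamics for discrete subgroups of $\operatorname{SL}_2(\mathbb C)$. arXiv:1909.02922.
\bibitem[Oh2]{Oh2} H. Oh. Critical exponents and equidistribution of geodesic submanifolds in infinite volume. Preprint, arXiv:2612.40056.
\bibitem[PT]{PT} J. Palis and F. Takens. {\em Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations.} Cambridge Univ. Press, 1993.
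\bibitem[Ra]{Ra} M. Ratner. On Raghunathan's measure conjecture. {\em Ann. of Math.} 134 (1991).
\bibitem[Ro]{Ro} T. Roblin. Ergodicit\'e et \'equidistribution en courbure n\'egative. {\em M\'em. Soc. Math. Fr.} 95 (2003).
\bibitem[Sh]{Sh} N. Shah. Closures of totally geodesic immersions in manifolds of constant negative curvature. In {\em Group theory from a geometrical viewpoint}, World Scientific, 1991.
\bibitem[Su]{Su} D. Sullivan. The density at infinity of a discrete group of hyperbolic motions. {\em Publ. Math. IH\'ES} 50 (1979).
\bibitem[Wi]{Wi} D. Winter. Mixing of frame flow for rank one locally symmetric spaces and measure classification. {\em Israel J. Math.} 210 (2015).
\end{thebibliography}
\end{document}
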